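\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Prob}{\mathbb P}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bt}[1]{b^{(2)}_{#1}}
\newcommand{\np}{\|\phi\|}

\title{Virtually fibred random groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random group is given by $n$ generators and $m$ long random relators.
We compute its $L^2$-Betti numbers when $m\ge n-1$, and decide whether it virtually fibres and whether it is coherent.
With probability tending to one, it is virtually free-by-cyclic if $m=n-1$, and it is virtually fibred but incoherent if $m\ge n$.
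In the first case we read the extreme terms of the Alexander polynomial from the graphs of the relators, and then pass from this polynomial to $L^2$-homology.
In the second case we construct explicit cochains in the Cayley complex.
\end{abstract}

\section{Introduction}

A random group is a group $G=\langle x_1,\dots,x_n\mid r_1,\dots,r_m\rangle$, $n\ge2$, whose relators are independent random cyclically reduced words of length about $\ell$. (The model is described in Section 2.) A statement holds \emph{a.a.s.} if its probability tends to $1$ as $\ell\to\infty$. The Euler characteristic of $G$ is a.a.s. $1-n+m$. A group \emph{fibres} if it maps onto $\Z$ with finitely generated kernel. It is \emph{coherent} if all its finitely generated subgroups are finitely presented.

Fibring of random groups was first studied for one relator, by means of Brown's criterion \cite{Br}. For $n=2$, Dunfield and D.~Thurston \cite{DT} showed that the probability of fibring is eventually between $0.0006$ and $0.975$. For $n\ge3$, Sapir and \v Spakulov\'a \cite{SS} showed that $G$ a.a.s. embeds in an ascending HNN extension of a free group. Kielak, Kropholler and Wilkes \cite{KKW} then treated several relators. They proved that if $m\le n-2$, then $G$ is a.a.s. coherent, with $L^2$-homology concentrated in degree one. For $m=n-1$ they obtained similar results, but only with positive probability. Two problems remained: to reach probability one when $m=n-1$, and to describe $G$ when $m\ge n$. The case $n=2$, $m=1$ follows from \cite{DL} and \cite{Ki}. We know of no earlier solution in the other cases.

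Here we solve both problems.

\medskip
\noindent{\bf Theorem A.} (Theorem \ref{thm:zero})
{\it Suppose $m=n-1$. Then a.a.s. all $L^2$-Betti numbers of $G$ vanish, $G$ is virtually (finitely generated free)-by-cyclic, and $G$ is coherent.}

\medskip
By the result of \cite{DT}, the word ``virtually'' cannot be omitted. With more relators, fibring persists but coherence is lost.

\medskip
\noindent{\bf Theorem B.} (Theorem \ref{thm:pos})
{\it Suppose $m\ge n$. Then a.a.s. $\bt1(G)=0$, $\bt2(G)=m-n+1$, $G$ virtually fibres, and $G$ is not coherent.}

\medskip
Together with \cite{KKW}, this completes the picture for all fixed $n$ and $m$. The $L^2$-homology of $G$ is a.a.s. concentrated in at most one degree, and $G$ is a.a.s. coherent exactly when its Euler characteristic is at most zero. Theorem B also holds at small positive density.

Our proof of Theorem A adapts the method of Hirasawa and Murasugi \cite[\S\S3.1, 5, 6.2]{HM}. To study the genus and fibredness of a family of knots, they draw the height graph of a continued fraction and read the extreme terms of the Alexander polynomial from it. These terms may cancel, and an essential part of their work is to measure how far the degree then drops. We do the same with the graphs of the relators. Such graphs also underlie \cite{Br,DT,SS,KKW}, where they are used when no cancellation occurs at the top. We allow cancellation, and show that the drop is bounded. Only a bounded part of each relator is then involved, and this lets us replace $G$ by a free group and apply an estimate of L\"uck \cite{Lu1}.

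If $m\ge n$, then there is in general no height function on $G$, and we use small cancellation instead. That argument imitates the computation of the kernel of the adjacency operator of a tree (compare \cite{BLS}). It also gives a second proof of the vanishing in Theorem A. It does not give Theorem \ref{thm:graph}, which applies to quotients of $G$ with no small cancellation hypothesis. In both cases, the step from $L^2$-Betti numbers to fibring rests on the theorems of Wise, Agol, Schreve, Kielak and Fisher quoted in Section 3.

Section 2 contains the precise statements. In Section 3, we define the graph of a relator, reduce the main theorems to the inequality $\bt1(G)<1$, and collect estimates on random words. In Section 4, we describe the top of the graph, and in Section 5, we determine the degree of the Alexander polynomial up to a bounded error. Theorem A is proved in Section 6. In Section 7, we construct the cochains needed for Theorem B, which is proved in Section 8. Section 9 gives two examples.

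\section{Statements of main theorems}

Fix $n\ge2$, put $q=2n-1$, and let $F$ be the free group on $x_1,\dots,x_n$. Choose any lengths $\ell_1,\dots,\ell_m$ in $[\ell/2,\ell]$. The relators $r_j$ are independent, and $r_j$ is uniform among the cyclically reduced words of length $\ell_j$. All estimates are uniform in the $\ell_j$. Hence they also cover relators chosen uniformly among cyclically reduced words of length at most $\ell$.

\begin{thm}\label{thm:zero}
Suppose $m=n-1$. Then a.a.s. $\bt i(G)=0$ for all $i$, and $G$ has a subgroup of finite index of the form $F'\rtimes\Z$, with $F'$ free of finite rank. In particular, $G$ is a.a.s. coherent.
\end{thm}

\begin{thm}\label{thm:pos}
Suppose $n\le m\le q^{\ell/(2000n^2)}$, where $m$ may depend on $\ell$. Then a.a.s. $\bt1(G)=0$ and $\bt2(G)=m-n+1$, and a subgroup of finite index in $G$ maps onto $\Z$ with a kernel that is finitely generated but not finitely presented.
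\end{thm}

Each of these follows from a more technical theorem.

Suppose first that $m=n-1$, and let $a(w)\in\Z^n$ be the vector of exponent sums of a word $w$. There is an epimorphism $\phi:F\to\Z$ that kills all relators. We choose one by any rule that depends only on $a(r_1),\dots,a(r_{n-1})$, and put $\np=\max_i|\phi(x_i)|$. Let $h(r_j)$ be the difference between the largest and smallest values of $\phi$ on the prefixes of $r_j$. Let $J=(\partial r_j/\partial x_i)$ be the Fox matrix. The \emph{girth} of a quotient of $F$ is the least length of a non-empty reduced word that is trivial in it.

\begin{thm}\label{thm:graph}
Suppose $m=n-1$, and let $\varepsilon>0$. There are $d$ and $R$ such that, for all large $\ell$, the following hold with probability at least $1-\varepsilon$.

(1) The kernel $K$ of $\phi:G\to\Z$ satisfies
\[
\sum_jh(r_j)-d\np\le\dim_\Q H_1(K;\Q)\le\sum_jh(r_j).
\]

(2) Let $\Gamma$ be any quotient of $G$ through which $\phi$ factors, with girth greater than $R$. Then the kernel of the map $L^2(\Gamma)^{n-1}\to L^2(\Gamma)^n$, $\xi\mapsto\xi J$, has von Neumann dimension at most $\varepsilon$.
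\end{thm}

The second technical theorem is deterministic. An \emph{occurrence} of a non-empty reduced word is a place where it is read in one of the cyclic words $r_j$ or $r_j^{-1}$. It is specified by $j$, a sign and a starting point. A \emph{piece} is a word with two different occurrences. We consider the condition
\begin{equation}\label{eq:P}
\text{every piece has length at most } s,\quad\text{where}\quad 1\le s\le\frac{\min_j\ell_j}{400n^2}.
\end{equation}
Let $M_u(j,i)$ be the number of pairs formed by an occurrence of a word of length $u$ in $r_j$ and a different occurrence of the same word in $r_i^{\pm1}$. Put
\begin{equation}\label{eq:lambda}
W(j,i)=M_1(j,i)+2\sum_{u\ge2}M_u(j,i),\qquad
\lambda=\max_{j\le n-1}\ \sum_{i\le n-1}\frac{W(j,i)}{\ell_j\ell_i}.
\end{equation}
We call $\lambda$ the \emph{overlap number}. It depends only on the first $n-1$ relators.

\begin{thm}\label{thm:det}
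Let $G$ have a presentation with $n$ generators and $m\ge n-1$ cyclically reduced relators satisfying \eqref{eq:P}. If $\lambda\le1+\frac1{10n}$, then $\bt1(G)=0$.
\end{thm}

\section{Preliminaries}

\noindent{\bf 3.1. The graph of a relator.}

Let $r=y_1\cdots y_N$ be a cyclically reduced word with $\phi(r)=0$, and put $p_i=y_1\cdots y_i$.

\begin{dfn}
The \emph{graph} of $r$ is the closed polygonal line whose $i$th vertex, $i\in\Z/N$, has \emph{height} $\phi(p_i)$. The largest height is denoted by $H(r)$, and a vertex of this height is a \emph{top vertex}. The \emph{depth} of the $i$th vertex is $H(r)-\phi(p_i)$.
\end{dfn}

For a generator $x$ we have
\begin{equation}\label{eq:fox}
\frac{\partial r}{\partial x}=\sum_{y_i=x}p_{i-1}-\sum_{y_i=x^{-1}}p_i .
\end{equation}
Thus each letter contributes one term, located at one of its two vertices. For a matrix $A$ over a group ring, $A^\phi$ is obtained by replacing each group element $g$ by $t^{\phi(g)}$. The \emph{degree} of a Laurent polynomial means its highest exponent, and $\deg0=-\infty$.

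When $m=n-1$, let $z$ be the first generator with $|\phi(z)|=\np$. Let $J_z$ be the square matrix obtained from $J$ by deleting the column of $z$, and put $\Delta=\det J_z^\phi$. By \eqref{eq:fox},
\begin{equation}\label{eq:upper}
\deg\Delta\le\sum_jH(r_j).
\end{equation}
If $\Delta\ne0$, then the Alexander polynomial, that is, the order of the $\Q[t^{\pm1}]$-module $H_1(K;\Q)$, is $\Delta\cdot(t-1)/(t^{\np}-1)$.

\medskip
\noindent{\bf 3.2. Reduction.}

Condition \eqref{eq:P} implies $C'(1/12)$, and it excludes proper powers and repeated relators. Let $X$ be the Cayley complex. A \emph{cell} means a closed $2$-cell of $X$, and $|\cdot|$ counts edges. We use the following known facts.

\begin{itemize}
\item[(F1)] $X$ is contractible, and $G$ is infinite, torsion-free and hyperbolic. The boundary of each cell is embedded. Two distinct cells meet in a path of at most $s$ edges, in a vertex, or not at all \cite[Chapter V]{LS}, \cite{MW}.
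\item[(F2)] A non-empty reduced closed edge path in $X$ contains an arc of the boundary of some cell $\tau$ of length greater than $\frac34|\tau|$ (Greendlinger's lemma \cite[Theorem V.4.4]{LS}).
\item[(F3)] $G$ is virtually compact special \cite{Wi,Ag2}. Hence it is virtually RFRS \cite{Ag1}, and its $L^2$-Betti numbers are integers \cite{Sc}.
\item[(F4)] Let $G$ be virtually RFRS and of type $\mathrm{FP}_k(\Q)$. A subgroup of finite index maps onto $\Z$ with kernel of type $\mathrm{FP}_k(\Q)$ if and only if $\bt i(G)=0$ for all $i\le k$ (\cite{Ki} for $k=1$, and \cite{Fi} in general).
\end{itemize}

Let $\partial_2$ be the second boundary map of the $L^2$-chain complex of $X$. It is given by $\xi\mapsto\xi J$. By (F1), $\bt i(G)=0$ for $i\ne1,2$, and
\begin{equation}\label{eq:betti}
\bt2(G)=\dim\ker\partial_2,\qquad \bt1(G)=n-1-\operatorname{rank}\partial_2=\bt2(G)-(m-n+1).
\end{equation}
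Dimensions and ranks here are those of von Neumann; see \cite{Lu2}.

\begin{prop}\label{prop:red}
Suppose that \eqref{eq:P} holds and $\bt1(G)<1$. If $m=n-1$, then $G$ has the properties in Theorem \ref{thm:zero}. If $m\ge n$, then it has those in Theorem \ref{thm:pos}.
\end{prop}

\begin{proof}
By (F3) and \eqref{eq:betti}, $\bt1(G)=0$ and $\bt2(G)=m-n+1$.

Let $m=n-1$. By (F4), a subgroup $G_0$ of finite index maps onto $\Z$ with kernel $F'$ of type $\mathrm{FP}_2(\Q)$. Since $\operatorname{cd}G\le2$, the group $F'$ is of type $\mathrm{FP}(\Q)$. Fel'dman's formula \cite[Theorem 5.5]{Bi} gives $\operatorname{cd}_\Q F'=\operatorname{cd}_\Q G_0-1\le1$. As $F'$ is torsion-free, it is free \cite{Du}. The group $G_0$ is coherent by \cite{FH}, and hence so is $G$.

Let $m\ge n$. By (F4) with $k=1$, a subgroup of finite index fibres. If the kernel were finitely presented, then (F4) with $k=2$ would give $\bt2(G)=0$, which is false.
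\end{proof}

\noindent{\bf 3.3. Random words.}

Below, $C$ and $c$ are positive constants that depend only on $n$, unless indicated otherwise.

There are at least $q^N$ cyclically reduced words of length $N$, and at most $\frac43q^u$ reduced words of length $u$. This gives the following comparison.

\begin{lem}\label{lem:cut}
Cut a cycle of $N$ positions into $k$ arcs. The law of a uniform cyclically reduced word is at most $(4/3)^k$ times the law under which the arcs carry independent uniform reduced words.
\end{lem}

\begin{lem}\label{lem:walk}
Let $w$ be a uniform reduced word of length $u\ge1$. Let $\psi:F\to\R$ be a homomorphism with $\max_i|\psi(x_i)|=1$, and let $D\ge0$. Then:

(1) $\Prob(\psi(p)\le D\text{ for all prefixes }p\text{ of }w)\le C(1+D)u^{-1/2}$.

(2) $\Prob(\psi(w)\in I)\le C(1+D)u^{-1/2}$ for every interval $I$ of length $2D$.

(3) $\Prob(a(w)=a)\le Cu^{-n/2}$ for every $a\in\Z^n$, and $\mathbb E|a(w)|^2\le Cu$.

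(4) A fixed reduced word $V$ fails to be a subword of $w$ with probability at most $Ce^{-cu}$, where $C$ and $c$ depend on $V$.
\end{lem}

\begin{proof}
The letters $y_1,y_2,\dots$ form a Markov chain, which we continue indefinitely. Given $y_i$, the mean of $\psi(y_{i+1})$ is $\psi(y_i)/q$. Hence
\[
Z_i=D+1-\psi(y_1\cdots y_i)-\frac{\psi(y_i)}{q-1}
\]
is a martingale, with $Z_1\le D+3$ and increments at most $2$ in absolute value. Its conditional variances are at least $c$, because two of the possible values of $\psi(y_{i+1})$ always differ by at least $1$. The bounded increments give the second moment bound in (3).

For (1) we may assume $0<Z_1$ and $D+3<\sqrt u$. Let $\theta$ be the first time that $Z_i$ leaves $(0,\sqrt u)$. Optional stopping for $Z_i$ gives $\Prob(Z_\theta\ge\sqrt u)\le(D+5)/\sqrt u$. Optional stopping for $Z_i^2$ then gives $\mathbb E\theta\le C(1+D)\sqrt u$. The event in (1) forces $Z_i>0$ for $i\le u$, so it implies $Z_\theta\ge\sqrt u$ or $\theta>u$. Markov's inequality proves (1).

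Given the past, the next $|V|+1$ letters contain $V$ with probability bounded below. This proves (4).

Call an even position \emph{free} if it has two neighbours and both carry generators different from its own. By the same argument on blocks of four letters, each generator occupies at least $cu$ free positions, outside an event of probability $Ce^{-cu}$. Condition on everything except the signs at the free positions. These signs are independent and fair. The bound $Ck^{-1/2}$ on the point probabilities of a sum of $k$ fair signs now gives (3). Applied to a generator with $|\psi(x_i)|=1$, it gives (2).
\end{proof}

\begin{lem}\label{lem:piece}
For $u\le\ell/8$, two different places in the cyclic words $r_j^{\pm1}$ begin the same word of length $u$ with probability at most $\frac43q^{-u}$. If $m\le q^{\ell/(2000n^2)}$, then \eqref{eq:P} holds a.a.s.
\end{lem}

\begin{proof}
Consider the two intervals of length $u$. If they lie in different relators, condition on one relator and apply Lemma \ref{lem:cut} to the other. If they lie in the same relator, cut it at a vertex interior to neither, and apply Lemma \ref{lem:cut} with $k=1$.

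Overlapping intervals read in opposite directions never agree, since their common part would be a non-empty reduced word equal to its inverse. In all other cases, each letter of the later interval is prescribed by earlier letters, and it takes the prescribed value with conditional probability at most $1/q$. This proves the first claim.

Take $u=\lfloor\ell/(800n^2)\rfloor$. A piece of length $u$ exists with probability at most $Cm^2\ell^2q^{-u}$, which tends to $0$.
\end{proof}

\section{Alexander polynomials (I)}

In this section and the next two, $m=n-1$. We first show that only a bounded part of each graph lies near the top, and that any given word appears close to the top.

\begin{prop}\label{prop:top}
Let $\varepsilon>0$ and $D\ge0$, and let $V$ be a reduced word. For every sufficiently large $L$, and then for all large $\ell$, the following hold for every $r_j$ with probability at least $1-\varepsilon$.

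(1) Any two vertices of depth at most $D\np$ are at most $L$ apart along the cyclic word.

(2) The $L$ letters following any top vertex contain $V$ as a subword.
\end{prop}

\begin{proof}
Fix $j$, write $N=\ell_j$, and condition on the other relators. By Lemmas \ref{lem:cut} and \ref{lem:walk}(3), there is $B=B(n,\varepsilon)$ such that $|a(r_j)|\le B\sqrt N$ with probability at least $1-\varepsilon/(2n)$. There are at most $C(B)N^{n/2}$ such vectors $a$. Each of them determines $\phi$, and hence $\psi=\phi/\np$. We fix $a$, and bound the probability that $a(r_j)=a$ and (1) or (2) fails.

(1) Suppose that two given vertices, at distance $u$ with $L<u\le N/2$, both have depth at most $D\np$. Cut the cycle into six arcs:
\begin{itemize}
\item three arcs of length at least $\lfloor u/3\rfloor$, which make up the segment between the two vertices;
\item two arcs of length $\lfloor N/8\rfloor$, one on each side of this segment;
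\item the remaining arc, which has length at least $N/4$.
\end{itemize}
By Lemma \ref{lem:cut}, we may treat them as independent, at the cost of a constant factor.

Four of the arcs have an end at one of the two vertices. Read from that end, each has $\psi\le D$ on all prefixes. The inverse of a uniform reduced word is uniform, so Lemma \ref{lem:walk}(1) bounds the probability of this by $C(D)N^{-1}u^{-1}$. The value of $\psi$ on the whole segment lies in $[-D,D]$. Applied to the middle third, Lemma \ref{lem:walk}(2) gives a further factor $C(D)u^{-1/2}$. Finally, $a(r_j)=a$ prescribes the exponent sums of the remaining arc, which gives a factor $CN^{-n/2}$.

Summing over $a$, over the $N$ positions of the segment, and over $u>L$, we obtain at most
\[
C(B,D)\,N^{n/2}\cdot N\cdot\sum_{u>L}N^{-1}u^{-3/2}N^{-n/2}\le C(B,D)\,L^{-1/2}.
\]

(2) Suppose that a given vertex is a top vertex and that the next $L$ letters do not contain $V$. Use four arcs: these $L$ letters, an arc of length $\lfloor N/8\rfloor$ on each side, and the rest. The first arc gives a factor $Ce^{-cL}$, by Lemma \ref{lem:walk}(4). The arc before it, read backwards, has $\psi\le0$ on all prefixes. The arc after it has $\psi\le L$ on all prefixes. These two give $C(1+L)N^{-1}$, and the last arc gives $CN^{-n/2}$. Summing over $a$ and the vertex, we obtain at most $C(B,V)(1+L)e^{-cL}$.

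Both bounds tend to $0$ as $L\to\infty$, and the proposition follows.
\end{proof}

In particular, $h(r_j)/\np$ tends to infinity in probability. So the error term in Theorem \ref{thm:graph}(1) is small compared with the main term.

\section{Alexander polynomials (II)}

The highest terms in the expansion of $\Delta$ can cancel (see Example \ref{ex:cancel}). We now show that the cancellation stops at a bounded depth. The proof is a switching argument of Littlewood--Offord type.

\begin{prop}\label{prop:deg}
For every $\varepsilon>0$ there is $d$ such that, for all large $\ell$,
\[
\Prob\Bigl(\deg\Delta\ge\sum_jH(r_j)-d\np\Bigr)\ge1-\varepsilon .
\]
\end{prop}

\begin{proof}
Choose $M$ with $n2^{-M}<\varepsilon/2$. Apply Proposition \ref{prop:top}(2) to the finitely many words $(yxy^3)^{8M+2}$, where $x$ and $y$ are distinct generators. We obtain $L$ such that, with probability at least $1-\varepsilon/2$, all these words occur within $L$ letters after a top vertex in every relator. Call this event $E$.

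Let $\Delta_j$ be the determinant of the first $j$ rows and columns of $J_z^\phi$, with $\Delta_0=1$. It suffices to show that, for each $j$, with probability at most $2^{-M}$ the event $E$ holds, $\Delta_{j-1}\neq0$, and the inequality
\begin{equation}\label{eq:step}
\deg\Delta_j\ge\deg\Delta_{j-1}+H(r_j)-(L+4)\np
\end{equation}
fails. Indeed, we may then take $d=(n-1)(L+4)$.

Condition on all the vectors $a(r_i)$ and on $r_1,\dots,r_{j-1}$. This fixes $\phi$, $z$, $\Delta_{j-1}$, and the generator $x\ne z$ of the $j$th column of $J_z$. Assume $\Delta_{j-1}\ne0$. Divide $r_j$ into consecutive blocks of four letters, with at most three letters left over. Call a block \emph{active} if it reads
\[
zxzz\qquad\text{or}\qquad zzxz.
\]
Condition also on the positions of the active blocks and on all letters outside them. The two words have the same exponent sums, the same first letter and the same last letter. Therefore the active blocks take their two values independently and with equal probability.

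The heights $\phi(p_{4i})$ do not depend on these choices. Let $H^*$ be their maximum, so that
\[
H^*\le H(r_j)\le H^*+3\np .
\]
Suppose $E$ holds. Then $(zxz^3)^{8M+2}$ occurs within $L$ letters after a top vertex. At least $4M$ consecutive periods of this occurrence avoid the base point of $r_j$. The period is $5$, so $M$ of them start at the start of a block, and these blocks are active. Their starting heights are distinct, since $\phi(zxz^3)=4\phi(z)+\phi(x)\ne0$. Hence $E$ implies the following property, which depends only on the data on which we have conditioned:
\begin{quote}
there are $M$ active blocks whose starting heights are distinct and at least $H^*-L\np$.
\end{quote}
Assume this property. Select $M$ such blocks, and fix the values of the other active blocks.

By \eqref{eq:fox}, switching an active block with starting height $b$ changes only one entry of $J_z^\phi$, the one in position $(j,j)$. It changes $\Delta_j$ by
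\[
\pm\,\Delta_{j-1}\,t^{b}\bigl(t^{\phi(z)}-t^{2\phi(z)}\bigr).
\]
For the selected blocks these polynomials have distinct degrees, all at least
\[
e=\deg\Delta_{j-1}+H^*-(L+1)\np .
\]
So any two of the $2^M$ choices give values of $\Delta_j$ whose difference has degree at least $e$. Consequently at most one choice has $\deg\Delta_j<e$. All the others satisfy \eqref{eq:step}.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:graph}(1).}
Apply \eqref{eq:upper} and Proposition \ref{prop:deg} to both $\phi$ and $-\phi$. With probability at least $1-2\varepsilon$, the difference between the highest and lowest exponents of $\Delta$ lies between $\sum h(r_j)-2d\np$ and $\sum h(r_j)$. By Subsection 3.1, $\dim_\Q H_1(K;\Q)$ is this difference minus $\np-1$. It remains to rename $\varepsilon$ and $d$.
\qed

\section{Proof of Theorem \ref{thm:zero}}

The next proposition turns information on the degree of a determinant into information on an $L^2$-kernel. The height of a group element is its value under $\phi$.

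\begin{prop}\label{prop:slab}
For $k,L\ge1$ and $\varepsilon>0$ there is $R$ with the following property. Let $\phi:F\to\Z$ be an epimorphism, and let $\Gamma$ be a quotient of $F$, of girth greater than $R$, through which $\phi$ factors. Let $T\ge1$ and $\nu\ge0$ be integers. Let $A$ and $S$ be $k\times k$ matrices over $\Z\Gamma$ and $\Z F$ respectively, such that:

(a) all terms of $A$ have height at most $0$, and $\deg\det A^\phi\ge-\nu$;

(b) all terms of $S$ have height in $(-T,0]$, and the image of $S$ is the part of $A$ of height greater than $-T$;

(c) $S$ is supported on words of length at most $L$, and in each row the absolute values of the coefficients sum to at most $2L+2$.

\noindent
Then the kernel of $\xi\mapsto\xi A$ on $L^2(\Gamma)^k$ has dimension at most $\nu/T+\varepsilon$.
\end{prop}

\begin{proof}
{\it Step 1. Reduction to one slab.}
Let $K$ be the kernel of $\phi$ in $\Gamma$. The \emph{slabs} are the sets $\{g:-(i+1)T<\phi(g)\le-iT\}$, $i\in\Z$. Let $B$ be the compression of $\xi\mapsto\xi A$ to the slab with $i=0$. After choosing an element of each height in $(-T,0]$, it becomes a $kT\times kT$ matrix over $\Z K$. By (b), it is determined by $S$. The compressions to the other slabs are translates of $B$, and their kernels have the same $K$-dimension.

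Let $U$ be the kernel in the statement, and $\kappa=\dim_\Gamma U$. We claim that
\begin{equation}\label{eq:slab}
T\kappa\le\dim_K\ker B.
\end{equation}
Consider the window formed by $M$ consecutive slabs. The compression to this window of the orthogonal projection onto $U$ has $K$-trace $MT\kappa$. It is a positive contraction whose image consists of restrictions of elements of $U$. So the closure $U'$ of the space of these restrictions has $\dim_KU'\ge MT\kappa$.

Choose $M_0$ so that all terms of $A$ have height at least $-M_0T$. In each slab of the window except the highest $M_0$, the equations $\xi A=0$ involve only the values of $\xi$ in the window. By (a), they are block triangular, with translates of $B$ on the diagonal. Hence
\[
\dim_KU'\le M_0kT+M\dim_K\ker B.
\]
Letting $M\to\infty$ proves \eqref{eq:slab}.

\smallskip
{\it Step 2. Passage to a finite matrix.}
By (c), $\|B\|^2\le C_0=k(2L+2)^2$. For every integer $u\ge1$,
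\begin{equation}\label{eq:trace}
\dim_K\ker B\le\tr_K(1-B^*B/C_0)^u .
\end{equation}
The right-hand side is a weighted count of closed paths that stay in the slab and have at most $2u$ steps, each step being a word of length at most $L$. We take $R=2uL$, where $u$ will be chosen below. Then the count is unchanged if $\Gamma$ is replaced by $F$, and $B$ by the compression $B_F$ of $S$ to the slab in $F$. This is a $kT\times kT$ matrix over $\Z K_F$, where $K_F$ is the kernel of $\phi$ in $F$.

Let $B_0$ be the integer matrix obtained from $B_F$ by augmentation. It is the matrix of multiplication by $A^\phi$ on $(\Q[t^{-1}]/(t^{-T}))^k$. The Smith normal form of $A^\phi$ over $\Q[[t^{-1}]]$ shows that $\operatorname{rank}B_0\ge kT-\nu$.

Choose a non-singular square submatrix of $B_0$ of maximal size, and a prime $p$ not dividing its determinant. The free group $K_F$ is residually a finite $p$-group. Choose a finite $p$-group quotient $P$ of $K_F$ in which the non-trivial elements $gwg^{-1}$ survive, where $g$ runs over chosen representatives of the $T$ heights, and $w\in K_F$ has length at most $R$. Over $P$, the matrix $B_F$ becomes an integer matrix $B_P$ of size $kT|P|$, with $\|B_P\|^2\le C_0$. Counting the same closed paths, we get
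\begin{equation}\label{eq:finite}
\tr_K(1-B^*B/C_0)^u=\frac1{|P|}\tr(1-B_P^*B_P/C_0)^u .
\end{equation}
The ring $\mathbb F_p[P]$ is local, so the chosen submatrix is invertible over it. Hence $\dim\ker B_P\le\nu|P|$.

\smallskip
{\it Step 3. Small eigenvalues.}
We use the argument of \cite{Lu1}. The product of the non-zero eigenvalues of $B_P^*B_P$ is a positive integer, and each of them is at most $C_0$. So, for $0<\eta<1$, at most $kT|P|\log C_0/\log(1/\eta)$ of them lie in $(0,\eta]$. With \eqref{eq:slab}, \eqref{eq:trace} and \eqref{eq:finite}, this gives
\[
\kappa\le\frac\nu T+\frac{k\log C_0}{\log(1/\eta)}+k\Bigl(1-\frac\eta{C_0}\Bigr)^u .
\]
Choose $\eta$, and then $u$, so that the last two terms sum to at most $\varepsilon$. These choices depend only on $k$, $L$ and $\varepsilon$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:graph}(2).}
Take an integer $d\ge1$ from Proposition \ref{prop:deg}, and an integer $D\ge2d/\varepsilon$. Take $L$ from Proposition \ref{prop:top}(1) for this $D$. We arrange that both conclusions hold with probability at least $1-\varepsilon$, and assume that they do. Put $T=D\np$ and $\nu=d\np$.

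For each $j$, choose a top vertex of $r_j$, and multiply the $j$th row of $J_z$ on the left by the inverse of the corresponding prefix. Let $A$ be the resulting matrix over $\Z\Gamma$. It satisfies (a), and its kernel has the same dimension as that of $J_z$.

The terms of $A$ of height greater than $-T$ come from vertices at most $L$ away from the chosen top vertices. Since $r_j=1$ in $\Gamma$, each such term is represented by the word of length at most $L$ that is read, forwards or backwards, from the top vertex to that vertex. These words, with the signs in \eqref{eq:fox}, define a matrix $S$ satisfying (b) and (c).

Apply Proposition \ref{prop:slab} with $k=n-1$ and with $\varepsilon/2$. The kernel of $J_z$ has dimension at most $d/D+\varepsilon/2\le\varepsilon$, and it contains the kernel of $J$.
\qed

\medskip
\noindent{\it Proof of Theorem \ref{thm:zero}.}
Let $0<\varepsilon<1$. By Lemma \ref{lem:piece}, condition \eqref{eq:P} holds a.a.s., and then the girth of $G$ exceeds $3\ell/8$ by (F2). So for large $\ell$ we may take $\Gamma=G$ in Theorem \ref{thm:graph}(2). By \eqref{eq:betti}, we have $\bt1(G)=\bt2(G)\le\varepsilon<1$ with probability at least $1-\varepsilon-o(1)$. Now apply Proposition \ref{prop:red}, and let $\varepsilon\to0$.
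\qed

\section{Construction of a cochain}

In this section we prove Theorem \ref{thm:det}, so we assume its hypotheses. A cell is \emph{selected} if it corresponds to one of $r_1,\dots,r_{n-1}$. We look for a $1$-cochain whose coboundary, on the selected cells, is close to the indicator function of a single cell. We start on the boundary of that cell. This creates errors on the neighbouring cells, and we correct them one generation at a time. The first task is to show that different corrections do not interfere.

\medskip
\noindent{\bf 7.1. Galleries.}

\begin{lem}\label{lem:cycle}
Let $\tau_1,\dots,\tau_N$ be distinct cells, $3\le N\le4n$, and let $v_i\in\tau_i\cap\tau_{i+1}$ be vertices, with indices modulo $N$. Then $v_{i-1}$ and $v_i$ are at most $4ns$ apart along $\partial\tau_i$.
\end{lem}

\begin{proof}
Let $\gamma_i$ be a shortest arc of $\partial\tau_i$ from $v_{i-1}$ to $v_i$, and put $\gamma=\gamma_1\cdots\gamma_N$. Suppose $|\gamma_i|>4ns$ for some $i$. By (F1), some edge of $\gamma_i$ lies in none of the other cells $\tau_j$. The closed path $\gamma$ crosses this edge exactly once, so its free reduction is not empty.

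By (F2), the union of the arcs $\gamma_j$ contains more than $\frac34|\tau|$ edges of some cell $\tau$. However, $\gamma_j$ contains at most $|\tau|/2$ edges of $\tau$ if $\tau_j=\tau$, and at most $s$ otherwise. The total is at most $|\tau|/2+4ns<\frac34|\tau|$, a contradiction.
\end{proof}

\begin{dfn}
Fix a selected cell $\sigma$. We define a rooted tree $\mathcal T$ of depth at most $2n$. Each node carries a selected cell and an arc of its boundary, called the \emph{far arc}. The root carries $\sigma$, and its far arc is all of $\partial\sigma$.

Let a node of depth less than $2n$ carry the cell $\rho$. It has one child for each selected cell $\tau\ne\rho$ that contains an edge of its far arc. This child carries $\tau$. Its far arc consists of the edges of $\partial\tau$ whose endpoints are both more than $4ns$ away from $\tau\cap\rho$ along $\partial\tau$.
\end{dfn}

By \eqref{eq:P}, the far arc $\alpha$ in a cell $\tau$ satisfies
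\begin{equation}\label{eq:far}
|\alpha|\ge|\tau|-(8n+3)s\ge\Bigl(1-\frac1{40n}\Bigr)|\tau|.
\end{equation}

\begin{lem}\label{lem:tree}
Different nodes of $\mathcal T$ carry different cells.
\end{lem}

\begin{proof}
Otherwise, take two nodes with the same cell at minimal distance $N\le4n$ in $\mathcal T$. The path between them gives cells $\tau_0,\tau_1,\dots,\tau_N=\tau_0$, where $\tau_1,\dots,\tau_N$ are distinct.

By construction, $N\ne1$. Also $N\ne2$, because siblings carry different cells, and the far arc of a node has no edge in the cell of its parent. So $N\ge3$, and the path has at least two interior nodes. For one of them, carrying $\tau_i$ say, its two neighbours on the path are its parent and one of its children. The child's cell contains a vertex of the far arc. This vertex is more than $4ns$ away, along $\partial\tau_i$, from every vertex that $\tau_i$ shares with the parent's cell. This contradicts Lemma \ref{lem:cycle}.
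\end{proof}

From now on we identify each node with its cell.

\medskip
\noindent{\bf 7.2. Proof of Theorem \ref{thm:det}.}

Let $\rho$ be a cell of $r_j$. The pairs counted by $M_u(j,i)$ correspond to the pairs formed by a cell $\tau\ne\rho$ of $r_i$ and a subpath of $\rho\cap\tau$ of length $u$. A path with $v\ge1$ edges has $v-u+1$ subpaths of length $u\le v$, and $v+2\sum_{u=2}^v(v-u+1)=v^2$. Hence $W(j,i)$ is the sum of $|\rho\cap\tau|^2$ over these cells $\tau$. For selected $\rho$, it follows that
\begin{equation}\label{eq:overlap}
\sum_{\tau\ne\rho,\ \tau\ \mathrm{selected}}\frac{|\rho\cap\tau|^2}{|\rho|\,|\tau|}\le\lambda .
\end{equation}

Let $\mathcal H\cong L^2(G)^{n-1}$ be the Hilbert space with orthonormal basis $e_\tau$ indexed by the selected cells. For an $L^2$-cochain $f$ on the edges of $X$, put
\[
\delta f=\sum_{\tau\ \mathrm{selected}}\frac{\langle f,\partial\tau\rangle}{\sqrt{|\tau|}}\,e_\tau .
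\]
This is a bounded $G$-equivariant operator. Its adjoint is the restriction of $\partial_2$ to $\mathcal H$, up to rescaling the basis. Let $\Pi$ be the orthogonal projection onto $(\operatorname{im}\delta)^\perp$. Then $\operatorname{rank}\partial_2\ge n-1-\tr_G\Pi$, and \eqref{eq:betti} gives
\begin{equation}\label{eq:Pi}
\bt1(G)\le\tr_G\Pi=\sum_{j=1}^{n-1}\|\Pi e_{\sigma_j}\|^2,
\end{equation}
where $\sigma_j$ is any cell of $r_j$.

Fix $\sigma=\sigma_j$ and its tree $\mathcal T$. For a node $\rho$ of depth less than $2n$, with far arc $\alpha$, let $f_\rho$ be $\sqrt{|\rho|}/|\alpha|$ times the restriction of the chain $\partial\rho$ to $\alpha$. Then
\[
\delta f_\rho=e_\rho+g_\rho,
\]
where $g_\rho$ is supported on the children of $\rho$. By \eqref{eq:far} and \eqref{eq:overlap},
\[
\|g_\rho\|^2\le\frac{|\rho|^2}{|\alpha|^2}\,\lambda
\le\Bigl(1-\frac1{40n}\Bigr)^{-2}\Bigl(1+\frac1{10n}\Bigr)\le1+\frac1{4n}.
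\]

Define $u_0=e_\sigma$ and $u_{i+1}=-\sum_\rho\langle u_i,e_\rho\rangle g_\rho$ for $0\le i<2n$. Then $u_i$ is supported on the nodes of depth $i$, and
\[
u_i-u_{i+1}=\delta\Bigl(\sum_\rho\langle u_i,e_\rho\rangle f_\rho\Bigr).
\]
So $\Pi u_i=\Pi e_\sigma$ for all $i$. By Lemma \ref{lem:tree}, the vectors $g_\rho$ have disjoint supports, and so do the vectors $u_i$. In particular, $\|u_i\|^2\le(1+\frac1{4n})^{2n}<2$. Averaging over $i$, we obtain
\[
\|\Pi e_\sigma\|^2\le\Bigl\|\frac1{2n+1}\sum_{i=0}^{2n}u_i\Bigr\|^2<\frac2{2n+1}<\frac1n .
\]
By \eqref{eq:Pi}, $\bt1(G)<1$. By (F3), $\bt1(G)=0$.
\qed

\section{Proof of Theorem \ref{thm:pos}}

It remains to compute the overlap number of random relators.

\begin{prop}\label{prop:lambda}
As $\ell\to\infty$, the overlap number $\lambda$ tends to $1$ in probability.
\end{prop}

\begin{proof}
Fix $i,j\le n-1$ and $u\ge1$. There are $2nq^{u-1}$ reduced words of length $u$. By Lemma \ref{lem:cut} and the ergodic theorem for finite Markov chains, the frequency of each of them in $r_j$, in $r_i$ and in $r_i^{-1}$ tends in probability to $1/(2nq^{u-1})$. If $i=j$, then the $\ell_j$ pairs of equal occurrences are excluded from $M_u$, but they are negligible. Hence
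\[
\frac{M_u(j,i)}{\ell_j\ell_i}\longrightarrow\frac1{nq^{u-1}}\quad\text{in probability.}
\]
By Lemma \ref{lem:piece}, the left-hand side has expectation at most $\frac83q^{-u}$ for $u\le\ell/8$, and a.a.s. it vanishes for all larger $u$. So we may sum over $u$:
\[
\frac{W(j,i)}{\ell_j\ell_i}\longrightarrow\frac1n\Bigl(1+\frac2{q-1}\Bigr)=\frac1{n-1}.
\]
The sum in \eqref{eq:lambda} has $n-1$ terms, and the proposition follows.
\end{proof}

By Lemma \ref{lem:piece} and Proposition \ref{prop:lambda}, the hypotheses of Theorem \ref{thm:det} hold a.a.s. Hence a.a.s. $\bt1(G)=0$, and Proposition \ref{prop:red} completes the proof of Theorem \ref{thm:pos}.
\qed

\section{Examples}

The first example shows the cancellation that Proposition \ref{prop:deg} controls. The second shows the role of the overlap number.

\begin{ex}\label{ex:cancel}
Take generators $z,x,y$, all of height $1$, and the relators
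\[
r_1=zxy^{-1}x^{-1},\qquad r_2=z^2xy^{-1}z^{-1}y^{-1}.
\]
Their graphs have heights $0,1,2,1,0$ and $0,1,2,3,2,1,0$. Each has a single top vertex, and both peaks read $xy^{-1}$. We find
\[
J_z^\phi=\begin{pmatrix}t-1&-t\\ t^2&-t^2-1\end{pmatrix},\qquad\Delta=t^2-t+1 .
\]
The leading coefficients of the two rows are equal, and the terms of degree $3$ cancel. So a unique top vertex in each relator does not make the matrix of leading coefficients non-singular. This is why Section 6 uses slabs of large thickness, and not only the top level.
\end{ex}

\begin{ex}
Let $n=3$ and $m=2$, and let $r_1,r_2$ be random words in $x_1$ and $x_2$ alone. Condition \eqref{eq:P} holds a.a.s., but $G$ is the free product of an infinite group and $\Z$. Hence $\bt1(G)\ge1$. The computation in Proposition \ref{prop:lambda}, for an alphabet of two generators, shows that $\lambda$ tends to $2$. Thus small cancellation alone does not give the conclusion of Theorem \ref{thm:det}.
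\end{ex}

\begin{thebibliography}{99}

\bibitem{Ag1} I. Agol, Criteria for virtual fibering, {\it J. Topol.} {\bf 1} (2008), 269--284.

\bibitem{Ag2} I. Agol, The virtual Haken conjecture (with an appendix by I. Agol, D. Groves and J. Manning), {\it Doc. Math.} {\bf 18} (2013), 1045--1087.

\bibitem{Bi} R. Bieri, {\it Homological Dimension of Discrete Groups}, 2nd ed., Queen Mary College Mathematical Notes, 1981.

\bibitem{BLS} C. Bordenave, M. Lelarge and J. Salez, The rank of diluted random graphs, {\it Ann. Probab.} {\bf 39} (2011), 1097--1121.

\bibitem{Br} K. S. Brown, Trees, valuations, and the Bieri--Neumann--Strebel invariant, {\it Invent. Math.} {\bf 90} (1987), 479--504.

\bibitem{DL} W. Dicks and P. A. Linnell, $L^2$-Betti numbers of one-relator groups, {\it Math. Ann.} {\bf 337} (2007), 855--874.

\bibitem{DT} N. M. Dunfield and D. P. Thurston, A random tunnel number one 3-manifold does not fiber over the circle, {\it Geom. Topol.} {\bf 10} (2006), 2431--2499.

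\bibitem{Du} M. J. Dunwoody, Accessibility and groups of cohomological dimension one, {\it Proc. London Math. Soc.} (3) {\bf 38} (1979), 193--215.

\bibitem{FH} M. Feighn and M. Handel, Mapping tori of free group automorphisms are coherent, {\it Ann. of Math.} {\bf 149} (1999), 1061--1077.

\bibitem{Fi} S. P. Fisher, Improved algebraic fibrings, {\it Compos. Math.} {\bf 160} (2024), 2203--2227.

\bibitem{HM} M. Hirasawa and K. Murasugi, Fibred torti-rational knots, arXiv:0810.4044.

\bibitem{Ki} D. Kielak, Residually finite rationally solvable groups and virtual fibring, {\it J. Amer. Math. Soc.} {\bf 33} (2020), 451--486.

\bibitem{KKW} D. Kielak, R. Kropholler and G. Wilkes, $\ell^2$-Betti numbers and coherence of random groups, {\it J. London Math. Soc.} (2) {\bf 106} (2022), 425--445.

\bibitem{Lu1} W. L\"uck, Approximating $L^2$-invariants by their finite-dimensional analogues, {\it Geom. Funct. Anal.} {\bf 4} (1994), 455--481.

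\bibitem{Lu2} W. L\"uck, {\it $L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}, Springer, 2002.

\bibitem{LS} R. C. Lyndon and P. E. Schupp, {\it Combinatorial Group Theory}, Springer, 1977.

\bibitem{MW} J. P. McCammond and D. T. Wise, Fans and ladders in small cancellation theory, {\it Proc. London Math. Soc.} (3) {\bf 84} (2002), 599--644.

\bibitem{SS} M. Sapir and I. \v Spakulov\'a, Almost all one-relator groups with at least three generators are residually finite, {\it J. Eur. Math. Soc.} {\bf 13} (2011), 331--343.

\bibitem{Sc} K. Schreve, The strong Atiyah conjecture for virtually cocompact special groups, {\it Math. Ann.} {\bf 359} (2014), 629--636.

\bibitem{Wi} D. T. Wise, Cubulating small cancellation groups, {\it Geom. Funct. Anal.} {\bf 14} (2004), 150--214.

\end{thebibliography}

\end{document}
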